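\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Vol}{Vol}
\def\CP{\mathbb{CP}}
\def\sA{\mathsf A}
\def\sB{\mathsf B}
\begin{document}

\title{Einstein Metrics, Blow-Ups,\\ and the Bianchi Identity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How far from minimal can a complex surface or a symplectic $4$-manifold be if it carries an Einstein metric? We show that, apart from the diffeotypes known to admit Einstein metrics with $\lambda\geq 0$, it must be of general type, and must arise from its minimal model $X$ by blowing up fewer than $c_1^2(X)/4$ points. The previous bound was $c_1^2(X)/3$. For complex surfaces, we show that $1/4$ is not optimal either.
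\end{abstract}

\bigskip

An {\em Einstein metric} is a Riemannian metric $g$ with $\mathrm{Ric}=\lambda g$ for some constant $\lambda$. It is not known which compact $4$-manifolds carry one; see \cite{bes,survey} for background. For manifolds that also admit a complex or symplectic structure, LeBrun \cite{source} settled the case $\lambda\geq 0$: such a metric exists if and only if the manifold is diffeomorphic to a del Pezzo, $K3$, Enriques, Abelian, or hyper-elliptic surface. We will call these diffeotypes {\em classical}. All our manifolds are connected, and complex or symplectic ones are given their natural orientation.

The purpose of this article is to say more about what happens when the sign of $\lambda$ is left free.

\begin{main}\label{A}
Let $M$ be a compact complex surface or a compact symplectic $4$-manifold, and suppose that $M$ admits a (possibly unrelated) Einstein metric. Then either $M$ is classical, or else $\lambda<0$, $M$ is of general type, and $M$ is obtained from its minimal model $X$ by blowing up
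$$k<\tfrac14\, c_1^2(X)$$
points. For complex surfaces one even has $k\leq(\frac14-\varepsilon)c_1^2(X)$, where $\varepsilon>0$ is an absolute constant.
\end{main}

Here a symplectic manifold is of general type if its minimal model has $c_1^2>0$ and $c_1$ pairs negatively with the symplectic class. Thus the classification of \cite{source} holds with no hypothesis on $\lambda$ whenever $4k\geq c_1^2(X)$.

The Hitchin--Thorpe inequality gives $k<c_1^2(X)$ in the general-type case. LeBrun lowered this bound in \cite{lno,lweyl}, and reached $k<c_1^2(X)/3$ in \cite{lric}. That is the bound recorded in \cite{source}, and to our knowledge it has not been improved since. Among the newly excluded manifolds are all blow-ups of minimal surfaces with $c_1^2=4$ at one point, and the blow-ups of a sextic in $\CP_3$ at six or seven points.

These obstructions come from the Seiberg--Witten equations
$$D_A\Phi=0,\qquad F_A^+=i\sigma(\Phi)$$
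of a spin$^c$ structure with determinant line bundle $L$. Let $c_1^+$ be the self-dual part of the harmonic representative of $c_1(L)$, and let $\chi$ and $\tau$ be the Euler characteristic and signature. The estimate of \cite{lric} implies that $(c_1^+)^2\leq\frac32(2\chi+3\tau)$ for an Einstein metric, provided the equations are solvable throughout its conformal class. We will prove the following.

\begin{main}\label{B}
Let $(M,g)$ be a compact oriented Einstein $4$-manifold on which the Seiberg--Witten equations have a solution with $\Phi\not\equiv0$. Then
$$(c_1^+)^2<\tfrac43\,(2\chi+3\tau)(M).$$
Moreover, for each $\Lambda$ there is an $\varepsilon(\Lambda)>0$ such that $\frac43$ may be replaced by $\frac43-\varepsilon(\Lambda)$ whenever $c_1^2(L)\geq0$ and $\chi\leq\Lambda(2\chi+3\tau)$.
\end{main}

One would like the constant to be $1$, its value for K\"ahler--Einstein metrics, since this would force $k=0$ in Theorem \ref{A}. But that inequality is false.

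\begin{main}\label{C}
There are compact symplectic $4$-manifolds with Einstein metrics for which the canonical spin$^c$ structure satisfies the hypothesis of Theorem \ref{B}, and $(c_1^+)^2=\frac98(2\chi+3\tau)$.
\end{main}

The estimate of \cite{lric} holds for arbitrary metrics, and it contains a term linear in the self-dual Weyl curvature $W_+$. Our plan is to cancel this term using the Bianchi identity $\delta W_+=0$. The model is the use of that identity in almost-K\"ahler geometry by Sekigawa \cite{sek} and LeBrun \cite{lharm}. In our setting the $2$-form is not closed and $W_+$ has no pointwise bound, so the identity must be cut off where $W_+$ is large. Most of the work lies in paying for the cut-off.

We begin with a solution as in Theorem \ref{B}. The Weitzenb\"ock formula for $\Phi$ forces $\lambda<0$, so we normalize $\lambda=-3$. Set
$$T=-W_+,\qquad P=\sqrt{2/3}\,|T|,\qquad F=-iF_A,\qquad h=|\Phi|^2/8,$$
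where $|T|^2$ is the sum of the squares of the eigenvalues of $T:\Lambda^+\to\Lambda^+$. On $U=\{\Phi\neq0\}$ we have $F^+=2h\omega$, where $\omega$ is the self-dual form with $|\omega|^2=2$ and $\omega\cdot\Phi=-2i\Phi$. Since $F$ represents $-2\pi c_1(L)$, Hodge theory and the Gauss--Bonnet and signature formulas give
\begin{equation}\label{top}
4\pi^2(c_1^+)^2\leq 8\int_M h^2,\qquad 4\pi^2(2\chi+3\tau)=3\int_M(2+P^2).
\end{equation}
Our goal is therefore to prove that $\int(2+P^2-2h^2)>0$.

The form $\omega$ defines an almost-complex structure on $U$. We identify $4$-forms with functions, and choose a local $(2,0)$-form $\Omega$ with $\Omega\wedge\bar\Omega=4$. Write
\begin{gather*}
\nabla\omega=\im(\eta\otimes\bar\Omega),\qquad \nabla\Omega=-iz\otimes\Omega+i\eta\otimes\omega,\\
T\omega=w\omega+\re(\bar b\,\Omega),\qquad T\Omega=b\,\omega-\tfrac12w\Omega+\gamma\bar\Omega ,
\end{gather*}
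with $z$ and $w$ real. Then $P^2=w^2+\frac43(|b|^2+|\gamma|^2)$. Let $D=d+iz\wedge$ act on forms that rotate like $\Omega$ under a change of frame, so that $D\Omega=i\eta\wedge\omega$. Because $g$ is Einstein, the curvature of $\Lambda^+$ and its Bianchi identity read
\begin{equation}\label{str}
\begin{gathered}
dz+\tfrac i2\eta\wedge\bar\eta=\omega+T\omega,\qquad D\eta=\Omega+T\Omega,\\
D(T\Omega)=i\eta\wedge T\omega .
\end{gathered}
\end{equation}

For a real $1$-form $x$, let $\alpha_x$ be the $(1,0)$-form with $\alpha_x\wedge\omega=\frac i2x\wedge\Omega$. Then $|\alpha_x|^2=\frac12|x|^2$ and $\alpha_x\wedge\bar\Omega=-\star x-ix\wedge\omega$. Define $\theta$ by $d\omega=-\theta\wedge\omega$. Then $\eta=\alpha_\theta+\nu$, where $\nu$ has type $(0,1)$. Put $n=|\nu|^2$ and
\begin{align*}
p(x)&=x\wedge\nu\wedge\omega, & q(x)&=-\tfrac12x\wedge\nu\wedge\Omega,\\
r(x,x')&=\tfrac i2x\wedge x'\wedge\Omega, & e(x)&=\tfrac i2dx\wedge\Omega .
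\end{align*}
In a unitary coframe one checks that
\begin{equation}\label{pq}
|p(x)|^2+|q(x)|^2=\tfrac12n|x|^2,\qquad (x\cdot x')^2+4|r(x,x')|^2\leq|x|^2|x'|^2 .
\end{equation}
Differentiating $\alpha_x\wedge\Omega=0$, $\nu\wedge\bar\Omega=0$, and the two displayed relations for $\alpha_x$ yields
\begin{equation}\label{Dalpha}
\begin{gathered}
D\alpha_x\wedge\Omega=q(x),\qquad D\alpha_x\wedge\omega=e(x)+\tfrac12p(x)+\tfrac12r(\theta,x),\\
\re(D\alpha_x\wedge\bar\Omega)=-\dv x-\tfrac12x\cdot\theta,\qquad D\nu\wedge\bar\Omega=n .
\end{gathered}
\end{equation}
In this notation, the equations take the following form.

\begin{lem}\label{eqs}
On $U$, the $1$-forms $\theta$ and $\xi=dh/h$ satisfy
\begin{align}
\dv\theta&=n-\tfrac12|\theta|^2-4+2w,\label{e1}\\
\dv\xi&=\tfrac12n+\tfrac34|\theta|^2-\theta\cdot\xi+4h-6,\label{e2}\\
e(\theta)&=b-\tfrac32p(\theta)+p(\xi).\label{e3}
\end{align}
\end{lem}

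\begin{proof}
Equation (\ref{e1}) is just $D\eta\wedge\bar\Omega=4-2w$, and does not involve the spinor.

Next let $\phi=\Phi/|\Phi|$, and put $Jx=i(x^{0,1}-x^{1,0})$, so that $(Jx)\cdot\phi=ix\cdot\phi$. Differentiating $\omega\cdot\phi=-2i\phi$ gives
$$\nabla\phi=\tfrac i2B\otimes\phi+\tfrac i4(\nabla\omega)\cdot\phi$$
for some real $1$-form $B$. On positive spinors, $d\omega$ and $d^*\omega=J\theta$ act in the same way. Hence $D_A\phi=\frac12(JB-\theta)\cdot\phi$, and the Dirac equation says that $B=J\beta$, where $\beta=\xi-\theta$. Taking the trace of the connection in the frame determined by $\phi$ and $\bar\Omega\cdot\phi$, we get $F=dz+d(J\beta)$; compare \cite{taubes}. Since $J\beta\wedge\omega=\star\beta$ and $J\beta\wedge\Omega=i\beta\wedge\Omega$, (\ref{str}) now gives
\begin{align*}
F\wedge\omega&=2+2w+\tfrac12n-\tfrac14|\theta|^2+\dv\beta+\theta\cdot\beta,\\
F\wedge\Omega&=2b-p(\theta)+2e(\beta)+2p(\beta).
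\end{align*}
These equal $4h$ and $0$, respectively. Using (\ref{e1}) and $d\beta=-d\theta$, we obtain (\ref{e2}) and (\ref{e3}).
\end{proof}

Evaluating (\ref{e2}) at a maximum of $h$ recovers the familiar bound $h\leq\frac32$. We also obtain
\begin{equation}\label{base}
\dv\big(h(\xi-\tfrac12\theta)\big)=h\,(Q_0+4h-4-w),\qquad Q_0=|\theta|^2-\tfrac32\theta\cdot\xi+|\xi|^2 .
\end{equation}
The term $hw$ here is the linear term to be cancelled. For this purpose we introduce
$$v=\tfrac34\theta-\tfrac12\xi,\qquad Y=\re\big[(\tfrac16\nu+\alpha_v)\wedge T\bar\Omega\big].$$
The $3$-form $Y$ does not depend on the choice of $\Omega$. For any real $1$-form $x$,
\begin{equation}\label{xY}
x\wedge Y=\tfrac12w\,x\cdot v+\re\big[\bar b\,\big(r(x,v)+\tfrac16p(x)\big)-\tfrac13\bar\gamma\,q(x)\big].
\end{equation}

\begin{lem}\label{dY}
Let $N=\frac34w^2+\frac{11}{12}|b|^2+\frac23|\gamma|^2$. Then
$$dY=N-hw+\tfrac12\theta\wedge Y+\re\big[\tfrac13\bar b\,p(v)+\bar\gamma\,q(v)\big].$$
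\end{lem}

\begin{proof}
If $\psi$ is $\nu$ or $\alpha_x$, the Bianchi identity gives
$$d(\psi\wedge T\bar\Omega)=D\psi\wedge T\bar\Omega+i\psi\wedge\bar\eta\wedge T\omega .$$
The last term has real part $-nw+\re\bar b\,p(\theta)$ in the first case, and $\frac12w\,x\cdot\theta+\re\bar b\,p(x)$ in the second. By (\ref{Dalpha}) and $D\nu=\Omega+T\Omega-D\alpha_\theta$, it follows that
\begin{align*}
d\re(\nu\wedge T\bar\Omega)&=2|b|^2+4|\gamma|^2-\tfrac32nw
+\re\big[\bar b\big(\tfrac12p(\theta)-e(\theta)\big)-\bar\gamma q(\theta)\big],\\
d\re(\alpha_v\wedge T\bar\Omega)&=\tfrac12w\dv v+\tfrac34w\,v\cdot\theta\\
&\qquad+\re\big[\bar b\big(e(v)+\tfrac32p(v)+\tfrac12r(\theta,v)\big)+\bar\gamma q(v)\big].
\end{align*}
Lemma \ref{eqs} gives $\dv v=\frac12n-v\cdot\theta+\frac32w-2h$, and $e(v)=\frac34e(\theta)$. Add one sixth of the first equation to the second. The terms in $nw$ cancel, and (\ref{e3}) eliminates $e(\theta)$. What remains is
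\begin{multline*}
dY=N-hw+\tfrac14w\,v\cdot\theta\\
+\re\big[\bar b\big(p(\tfrac13v+\tfrac1{12}\theta)+\tfrac12r(\theta,v)\big)+\bar\gamma\,q(v-\tfrac16\theta)\big].
\end{multline*}
By (\ref{xY}), this is the claim.
\end{proof}

We now cut off $Y$ where $\rho=P/h$ is large. Define three $C^1$ functions of $\rho$ by
$$
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|ccc}
 &\varphi&\zeta&\kappa\\ \hline
\rho\leq1&\rho-\frac{\rho^3}{6}&\frac{\rho^2}{18}&\frac{\rho^4}{72}\\
\rho\geq1&\frac43-\frac1{2\rho}&\frac16-\frac1{9\rho}&\frac\rho6-\frac{19}{72}+\frac1{9\rho}
\end{array}
$$
and consider the $3$-form
$$\Theta=\frac\varphi\rho\,Y-\frac\kappa\rho\star dP-h\star\big(\zeta\theta+\xi-\tfrac12\theta\big).$$
It is $C^1$ on $U$, and smooth near the zeros of $T$. The terms containing $\zeta$ and $\kappa$ are there to supply positive multiples of $n$ and $|dP|^2$.

Where $T\neq0$, set
$$(c,\hat b,\hat\gamma)=(w,b,\gamma)/P,\qquad \delta=4\det T/P^3,\qquad y=dP/P .$$
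Thus $d\rho=\rho(y-\xi)$. Einstein metrics with $\lambda=-3$ satisfy the Weitzenb\"ock formula $\dv d|T|^2=2|\nabla T|^2-12|T|^2+36\det T$ \cite{derd} and the refined Kato inequality $|\nabla T|^2\geq\frac53\big|d|T|\big|^2$ \cite{gl}. Hence
$$\dv dP\geq\tfrac23P|y|^2-6P+3\delta P^2 .$$
Let a dot denote $\rho\,d/d\rho$. Combining this inequality with (\ref{e1}), (\ref{base}), (\ref{xY}) and Lemma \ref{dY}, we obtain
\begin{equation}\label{master}
d\Theta\leq 2+P^2-2h^2-Z-h\Gamma .
\end{equation}
Here $Z$ collects the terms without derivatives. With $\ell=4\zeta+6\kappa$,
\begin{align*}
Z&=2\big(1-h-\tfrac14h\ell\big)^2+h^2G,\\
G&=\rho^2-\ell-\tfrac18\ell^2-(\rho-\varphi-2\zeta\rho)c-\varphi\rho N/P^2+3\kappa\rho\,\delta .
\end{align*}
The remaining terms are $\Gamma=Q+\zeta n-\mathcal E_1-\mathcal E_2$, where
\begin{align*}
Q&=Q_0+\zeta(\theta\cdot\xi-\tfrac12|\theta|^2)+\tfrac23\kappa|y|^2+(y-\xi)\cdot\big(\dot\zeta\theta+(\dot\kappa-\kappa)y\big),\\
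\mathcal E_1&=\tfrac12c\,m\cdot v+\re\big[\bar{\hat b}\,r(m,v)\big],\qquad
\mathcal E_2=\re\big[\bar{\hat b}\,p(u_1)+\bar{\hat\gamma}\,q(u_2)\big],
\end{align*}
and
$$m=\tfrac12\varphi\theta-(\varphi-\dot\varphi)(y-\xi),\qquad u_1=\tfrac13\varphi v+\tfrac16m,\qquad u_2=\varphi v-\tfrac13m .$$
Where $T=0$, (\ref{master}) holds with $Z=2(1-h)^2$ and $\Gamma=Q_0$, by (\ref{base}).

The next two lemmas are purely algebraic. In them, and afterwards, $\epsilon_0$ denotes a positive absolute constant that may decrease from line to line.

\begin{lem}\label{zero}
$Z\geq\epsilon_0\big((h-1)^2+P^2\big)$.
\end{lem}

\begin{proof}
Since $\ell\leq\rho$, it suffices to show that $G\geq\epsilon_0\rho^2$. Using $c^2+\frac43(|\hat b|^2+|\hat\gamma|^2)=1$, we have
\begin{align*}
N/P^2&=\tfrac34-\tfrac1{16}(1-c^2)-\tfrac14|\hat\gamma|^2,\\
\delta&=c^3-4c|\hat\gamma|^2+2c|\hat b|^2+4\re(\bar{\hat\gamma}\hat b^2).
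\end{align*}
Put $a=(1+c)/2\in[0,1]$. Bounding the last term below by $-4|\hat\gamma||\hat b|^2$ and eliminating $|\hat b|^2$ gives
$$\delta+1\geq(a-|\hat\gamma|)^2(4+4|\hat\gamma|-2c)\geq2(a-|\hat\gamma|)^2 .$$
Let $I=\rho-\varphi-2\zeta\rho$, and suppose that $H$ satisfies
\begin{equation}\label{H}
0\leq H\leq2I,\qquad H\Big(\frac4{\varphi\rho}+\frac1{6\kappa\rho}\Big)\leq1 .
\end{equation}
Then $\frac14\varphi\rho|\hat\gamma|^2+6\kappa\rho(a-|\hat\gamma|)^2\geq Ha^2$ by Cauchy--Schwarz, while $\frac1{16}\varphi\rho(1-c^2)\geq Ha(1-a)$. Since $-Ic+Ha\geq H-I$, we conclude that
$$G\geq G_0:=\rho^2-\ell-\tfrac18\ell^2-\tfrac34\varphi\rho-3\kappa\rho-I+H .$$

For $\rho\leq1$ we have $I=\rho^3/18$, and $H=\rho^5/18$ satisfies (\ref{H}). Then
$$\frac{G_0}{\rho^2}=\frac{(1-\rho)^2}{36}+\frac{\rho^3}{72}+\frac{\rho^2}{8}\Big[\frac19-\Big(\frac29+\frac{\rho^2}{12}\Big)^2\Big],$$
which is positive on $[0,1]$.

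For $\rho=1+t\geq1$ we have
$$\varphi\rho=\frac{5+8t}6,\qquad 6\kappa\rho=\frac{1+5t+12t^2}{12},\qquad I=\frac1{18}+\frac t6+\frac{t^2}{2\rho}.$$
Take $H=(2+9t)/36$. The first condition in (\ref{H}) is clear, and the second reads
$$14+99t+210t^2+216t^3\leq15+99t+300t^2+288t^3 .$$
Finally,
$$10368\,\rho^2G_0=167+726t-2313t^2+1080t^3+3888t^4 .$$
This quartic is positive for $t\geq0$, because $167+3888t^4>1600t^2$ and $726t+1080t^3\geq1700t^2$. It is therefore at least $\epsilon_0\rho^4$.
\end{proof}

\begin{lem}\label{grad}
$\Gamma\geq\epsilon_0\big(|\theta|^2+|\xi|^2\big)$.
\end{lem}

\begin{proof}
We treat $\theta,\xi,y,\nu$ and the direction $(c,\hat b,\hat\gamma)$ as independent variables, and first reduce to four sets of coefficients.

For $\rho\leq1$, use $\rho\nu$ and $\rho^2y$ as variables in place of $\nu$ and $y$. This replaces $\zeta,\varphi,m$ by $\zeta/\rho^2,\varphi/\rho,m/\rho$, and multiplies $\mathcal E_1$ by $\rho$. Regard that last factor as an independent parameter in $[0,1]$. Then $\Gamma$ is affine in $\rho^2$, so it is enough to treat $\rho=0$ and $\rho=1$, with $|\mathcal E_1|$ in place of $\mathcal E_1$.

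For $\rho\geq1$, $\Gamma$ is affine in $u=1/\rho$, except for the term $\frac19\rho|y|^2$ in $Q$. In that term, replace $\rho$ by its lower bound $2-u$ when $u\geq\frac12$, and by $6-9u$ when $u\leq\frac12$. It is then enough to treat $u=1,\frac12,0$.

View $Q$ as a symmetric $3\times3$ matrix indexed by $(\theta,\xi,y)$, with $Q_{\xi\xi}=1$, and view $m$ and $v=(\frac34,-\frac12,0)$ as coefficient vectors. The four cases are as follows.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccc|ccccc}
&\varphi&\zeta&m&Q_{\theta\theta}&Q_{\theta\xi}&Q_{\theta y}&Q_{\xi y}&Q_{yy}\\ \hline
\rho=0&1&\frac1{18}&(\frac12,0,-\frac13)&1&-\frac34&\frac1{18}&0&\frac{11}{216}\\
\rho=1&\frac56&\frac1{18}&(\frac5{12},\frac13,-\frac13)&\frac{35}{36}&-\frac79&\frac1{18}&-\frac1{48}&\frac{11}{216}\\
u=\frac12&\frac{13}{12}&\frac19&(\frac{13}{24},\frac56,-\frac56)&\frac{17}{18}&-\frac{13}{18}&\frac1{36}&-\frac{11}{144}&\frac{13}{72}\\
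u=0&\frac43&\frac16&(\frac23,\frac43,-\frac43)&\frac{11}{12}&-\frac23&0&-\frac{19}{144}&\frac{163}{216}
\end{array}
$$
In each case $Q_{\theta\theta}>Q_{\theta\xi}^2$, and the determinants are approximately $0.0192$, $0.0170$, $0.0731$ and $0.3404$. So $Q$ is positive definite. Let $\langle\,,\rangle$ and $\|\cdot\|$ be the inner product and norm defined by $Q^{-1}$ on coefficient vectors, and set
$$\sA_0=\tfrac14\|v\|\|m\|,\qquad \sA_1=\tfrac14|\langle v,m\rangle|,\qquad \sB_j=\frac{3\|u_j\|^2}{32\zeta}.$$
Write $s_1=\frac43|\hat b|^2$ and $s_2=\frac43|\hat\gamma|^2$, so that $c^2+s_1+s_2=1$.

Choose real linear combinations $x_1,x_2,x_3$ of $\theta,\xi,y$ with $Q=\sum|x_j|^2$, $v=\|v\|x_1$ and $m=m_1x_1+m_2x_2$. Expand $u_1$ and $u_2$ in the $x_j$. The first formula in (\ref{pq}) and Cauchy--Schwarz give
$$\mathcal E_2\leq\Big[\tfrac12n\big(|\hat b|^2\|u_1\|^2+|\hat\gamma|^2\|u_2\|^2\big)Q\Big]^{1/2}\leq\zeta n+(\sB_1s_1+\sB_2s_2)Q .$$
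The second formula in (\ref{pq}) gives
\begin{align*}
|\mathcal E_1|&\leq\tfrac12\|v\|\Big(|cm_1||x_1|^2+\sqrt{c^2+|\hat b|^2}\,|m_2||x_1||x_2|\Big)\\
&\leq\Big(\sA_1|c|+\sqrt{\sA_0^2c^2+\tfrac34(\sA_0^2-\sA_1^2)s_1}\Big)Q ,
\end{align*}
where the last step takes the larger eigenvalue of a $2\times2$ matrix. Now use $2\sqrt f\leq\mu+f/\mu$, with $\mu=(\sA_0+\sA_1)/2\sB_2$ for $|c|=\sqrt{c^2}$, and with $\sA_0$ times this value for the other square root. Provided that
\begin{equation}\label{side}
\sB_1/\sB_2\leq(\sA_0+3\sA_1)/4\sA_0 ,
\end{equation}
we obtain
$$|\mathcal E_1|+\mathcal E_2\leq\zeta n+SQ,\qquad S=\sB_2+\frac{(\sA_0+\sA_1)^2}{4\sB_2}.$$
Inverting the four rational matrices gives these values, rounded to three places.
$$
\begin{array}{c|ccc|cccc|c}
&\|v\|^2&\langle v,m\rangle&\|m\|^2&\sA_0&\sA_1&\sB_1&\sB_2&S\\ \hline
\rho=0&.623&.859&4.161&.403&.215&.473&.865&.975\\
\rho=1&.657&.921&4.792&.444&.230&.454&.805&.946\\
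u=1/2&.609&.687&6.585&.500&.172&.291&.801&.942\\
u=0&.618&.692&7.946&.554&.173&.250&.769&.940
\end{array}
$$
In the four rows, the left side of (\ref{side}) is below $.55,.57,.37,.33$, and the right side is above $.64,.63,.50,.48$. Thus $\Gamma\geq Q/50$ in each case, and the lemma follows.
\end{proof}

We can now integrate. Let $\mathcal D=(h-1)^2+P^2+|dF^+|^2$.

\begin{lem}\label{integral}
$\displaystyle \tfrac43(2\chi+3\tau)-(c_1^+)^2\geq\epsilon_0\int_M\mathcal D .$
\end{lem}

\begin{proof}
We have $dF^+=2h(\xi-\theta)\wedge\omega$ and $h\leq\frac32$. So (\ref{master}) and Lemmas \ref{zero} and \ref{grad} give
$$d\Theta\leq2+P^2-2h^2-\epsilon_0\mathcal D\quad\text{on }U.$$
The form $\Theta$ is bounded on $U$. Indeed, $\varphi$, $\zeta$ and $\kappa/\rho$ are bounded, $P$ is Lipschitz, and $h(|\theta|+|\xi|+|\nu|)\leq C|\Phi||\nabla\Phi|$. By B\"ar's theorem \cite{bar}, the zero set of a non-trivial solution of a Dirac equation has Hausdorff codimension at least $2$. There are therefore cut-offs $0\leq f_j\leq1$, compactly supported in $U$, with $f_j\to1$ on $U$ and $\int|df_j|\to0$. Then $\int f_j\,d\Theta\to0$, and so $\int(2+P^2-2h^2)\geq\epsilon_0\int\mathcal D$. Now apply (\ref{top}).
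\end{proof}

If $\mathcal D$ vanishes on an open set, then $W_+=0$ and $d\omega=0$ there. Armstrong \cite{arm} showed that this cannot happen. We include a short proof in the present notation.

\begin{lem}[Armstrong]\label{local}
An Einstein metric with $\lambda=-3$ and $W_+=0$ admits no closed self-dual form $\omega$ with $|\omega|^2=2$, even locally.
\end{lem}

\begin{proof}
Otherwise $\eta=\nu$, and $n=4$ by (\ref{e1}). Choose a coframe with $\bar\nu=\sqrt2\,\vartheta^1$, $\Omega=\vartheta^1\wedge\vartheta^2$ and $\omega=\frac i2\sum\vartheta^j\wedge\bar\vartheta^j$. The equations $D\nu=\Omega$ and $D\Omega=i\nu\wedge\omega$ become
$$d\vartheta^1=iz\wedge\vartheta^1+\tfrac1{\sqrt2}\bar\vartheta^1\wedge\bar\vartheta^2,\qquad \vartheta^1\wedge(d\vartheta^2+2iz\wedge\vartheta^2)=0 .$$
Thus $\vartheta^1\wedge\bar\vartheta^1$ is closed, and hence so is $\vartheta^2\wedge\bar\vartheta^2$. This forces $d\vartheta^2=-2iz\wedge\vartheta^2+f\vartheta^1\wedge\bar\vartheta^2$ for some function $f$. By (\ref{str}), $dz=\frac i2(3\vartheta^1\wedge\bar\vartheta^1+\vartheta^2\wedge\bar\vartheta^2)$, so $d^2\vartheta^2=0$ reads
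$$(3-|f|^2)\,\vartheta^1\wedge\bar\vartheta^1\wedge\vartheta^2+(df+5ifz)\wedge\vartheta^1\wedge\bar\vartheta^2=0 .$$
Therefore $|f|^2=3$, and $df/f+5iz$ is an imaginary $1$-form in the span of $\vartheta^1$ and $\bar\vartheta^2$. Such a form vanishes. Hence $dz=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The strict inequality follows from Lemmas \ref{integral} and \ref{local}.

Suppose that the second assertion fails for some $\Lambda$, and take a sequence of examples along which $(c_1^+)^2/(2\chi+3\tau)\to\frac43$. By Lemma \ref{integral} and (\ref{top}), $\int\mathcal D=o(1)\int(2+P^2)$. Since $P^2\leq\mathcal D$, the mean value $\delta_j>0$ of $\mathcal D$ tends to zero, and $2\chi+3\tau=O(\Vol)$. The bound on $\chi$ and the Gauss--Bonnet formula then bound the mean value of $|\mathrm{Rm}|^2$. Also, $c_1^2(L)\geq0$ gives $\int|F^-|^2\leq\int|F^+|^2\leq18\Vol$. Thus
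$$f_j=|\mathrm{Rm}|^2+|F|^2+\mathcal D/\delta_j$$
has bounded mean value.

For any $R\leq1$, Fubini's theorem and the Bishop--Gromov inequality provide points $x_j$ such that the mean of $f_j$ over $B(x_j,R)$ is bounded independently of $j$ and $R$. In particular, $\int_{B(x_j,R)}|\mathrm{Rm}|^2=O(R^4)$. Cheeger and Tian \cite[Theorem 0.8]{ct} proved that, when $|\lambda|\leq3$, $R\leq1$, and this integral is below an absolute constant, one has $|\mathrm{Rm}|\leq CR^{-2}$ on $B(x_j,R/2)$. Fix $R$ so small that this applies.

Next fix $R'\leq R/8$ so small that the curvature bound makes $\exp_{x_j}$ a local diffeomorphism on the ball of radius $4R'$. We count preimages as in \cite{cgt}. If one point of $B(x_j,R')$ has $K$ preimages within radius $R'$, then, by lifting paths, every point of $B(x_j,R')$ has at least $K$ preimages within radius $3R'$. So $K\Vol B(x_j,R')$ is bounded. Together with Bishop--Gromov, this bounds the integral of $f_j\circ\exp_{x_j}$ over the ball of radius $R'$.

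The pulled-back metrics are Einstein, have bounded curvature, and do not collapse, so they subconverge smoothly on a smaller ball. The pulled-back Seiberg--Witten solutions have $|\Phi|$ and $\int|F|^2$ bounded, so in Coulomb gauge they subconverge smoothly on a still smaller ball. Since $\delta_j\to0$, the limit has $\mathcal D\equiv0$. This contradicts Lemma \ref{local}.
\end{proof}

The passage from the estimate to the classification follows \cite{lric,source}.

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $M$ is not classical. Then $\lambda<0$ by \cite{source}, so $c_1^2(M)=2\chi+3\tau>0$. In the complex case, $M$ is therefore projective \cite{bpv}, and is either rational or of general type. The first possibility would make $M$ classical. In particular, we may regard $M$ as symplectic in both cases.

We use the following consequence of results of Taubes \cite{taubes,taubes2} and Liu \cite{liu}; see the proof of \cite[Lemma 3]{source}. If a symplectic $4$-manifold with $c_1^2>0$ is not diffeomorphic to a del Pezzo surface, then $c_1$ pairs negatively with the symplectic class, and the Seiberg--Witten equations of the canonical spin$^c$ structure are solvable for every metric. This applies to $M=X\#k\overline{\CP}_2$. It also applies to $X$, since $M$ would be classical if $X$ were diffeomorphic to a del Pezzo surface. Hence $M$ is of general type.

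The sign of each exceptional class $E_j$ can be reversed by an orientation-preserving diffeomorphism of $M$. So the equations for our Einstein metric are solvable with $c_1(L)=c_1(X)+\sum\pm E_j$, for any choice of signs, and $\Phi\not\equiv0$ because $c_1^2(L)>0$. Choose the signs so that $\pm E_j\cdot c_1(X)^+\geq0$. Then Theorem \ref{B} gives
$$c_1^2(X)\leq\big(c_1(X)^+\big)^2\leq(c_1^+)^2<\tfrac43\big(c_1^2(X)-k\big),$$
which says that $k<c_1^2(X)/4$.

In the complex case, Noether's inequality gives $\chi(\mathcal O_X)\leq\frac12c_1^2(X)+3\leq\frac72c_1^2(X)$. Hence
$$\chi(M)\leq12\chi(\mathcal O_X)\leq42\,c_1^2(X)<56\,c_1^2(M).$$
We may therefore replace $\frac43$ by $\frac43-\varepsilon(56)$ above, and the last assertion follows.
\end{proof}

Since $c_1^2(X)\geq b_+(X)-5$ for minimal surfaces of general type, and $b_+\leq3$ for the classical diffeotypes, we can also improve the factor $\frac23$ in the geographical inequality of \cite{source}.

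\begin{cor}
A compact complex surface that admits an Einstein metric satisfies $c_1^2>\frac34(b_+-5)$.
\end{cor}

It remains to produce the examples of Theorem \ref{C}. We use surface bundles with both orientations, as Kotschick did in \cite{kot}.

\begin{proof}[Proof of Theorem \ref{C}]
Let $\pi:S\to B$ be a Kodaira fibration, and let $\chi$ and $\tau$ refer to its complex orientation. The canonical class $K$ is ample, so $S$ has a K\"ahler--Einstein metric $g$ \cite{aubin,yau}. By Thurston's construction \cite{thurston}, the reverse-oriented manifold $\overline S$ is symplectic, with canonical class $a=K-2\pi^*K_B$. It has $b_+\geq2$, because $b_1(S)\geq4$ and $\chi\geq\tau$. So the equations of its canonical spin$^c$ structure are solvable for $g$ \cite{taubes}.

On $S$ we have $K\cdot\pi^*K_B=\chi$, and hence $a\cdot K=3\tau$ and $a^2=3\tau-2\chi$. The class $a$ has type $(1,1)$, so its self-dual part on $\overline S$ is its primitive part on $S$. Therefore, on $\overline S$,
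$$(c_1^+)^2=\frac{9\tau^2}{2\chi+3\tau}+2\chi-3\tau=\frac{4\chi^2}{4\chi^2-9\tau^2}\,(2\chi-3\tau).$$
This is non-zero, so $\Phi\not\equiv0$. Catanese and Rollenske \cite{cr} constructed Kodaira fibrations with $c_1^2/c_2=8/3$, that is, with $3\tau=2\chi/3$. For these the factor in front of $2\chi-3\tau$ equals $9/8$.
\end{proof}

The same factor tends to $\frac43$ precisely as $c_1^2/c_2$ tends to $3$. Theorem \ref{B}, with $\Lambda=1$, thus gives another proof of the recent theorem of Lin \cite{lin} that the slopes of Kodaira fibrations are bounded away from $3$. Unlike Lin's, our constant is not effective.

We have not settled the question, raised in \cite{source}, of whether a non-minimal surface of general type can carry an Einstein metric at all. Nor have we found the best constant in Theorem \ref{B}, which lies between $\frac98$ and $\frac43$. Theorem \ref{C} shows that a general inequality of this form cannot push the fraction in Theorem \ref{A} below $\frac19$. Reaching $\frac19$ in this way would also prove that $8/3$ is the largest slope of a Kodaira fibration. To rule out every blow-up, one will have to use more about the exceptional spheres than their effect on $(c_1^+)^2$.

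\end{document}
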